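\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{\par\noindent{\it Proof.-} \ignorespaces}{\hfill$\square$\par\medskip}

\begin{document}

\title{Landau-Fermi-Dirac Equation beyond the Coulomb Potential:\\
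Global Regularity \& Scattering for Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spatially inhomogeneous Landau equation for fermions is studied
for soft potentials of exponent $\g$. We construct global smooth
solutions from initial data of arbitrary size when $-3<\g\le-1$ in
the whole space and when $-3<\g<-4/3$ on the torus. Golding and
Henderson obtained such a result for the Coulomb exponent $\g=-3$, at
which the exclusion principle bounds the collision frequency, and
asked for which other exponents it holds. Our proof propagates all
velocity moments by means of dispersion, and then turns these
integral bounds into pointwise ones by a De Giorgi iteration which
requires no lower bound on the diffusion matrix. In the whole space
and for $-7/5<\g\le-1$ we also determine the long-time asymptotics:
the spatial density of every solution decays like $t^{-3}$, and the
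solution converges to a solution of the free transport equation.
\end{abstract}

\section{Introduction}

In kinetic models of a Fermi gas, the exclusion principle enters
through the mobility $f(1-f)$, which confines the distribution
function to the interval $[0,1]$. The simplest diffusive model of this
kind is the Fermi-Dirac-Fokker-Planck equation
$\p_tf=\Delta_vf+\dv_v[vf(1-f)]$. Carrillo, Lauren\c{c}ot and Rosado
\cite{CLR} solved it globally and described its long-time behaviour
with no restriction on the size of the data; see also \cite{AL}.
Spatially inhomogeneous versions are treated in \cite{NS,APT,To}. In
these equations the particles collide with a fixed background, which
prescribes the diffusion and the friction.

We address the same two questions, global existence and long-time
asymptotics for large data, when the fermions move in space and
collide with each other. The Fokker-Planck equation is then the
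Landau-Fermi-Dirac equation
\begin{equation}\label{eq:lfd}
\p_tf+v\cdot\nabla_xf=Q(f),\qquad t>0,\ x\in\Omega,\ v\in\R^3,
\end{equation}
where $\Omega=\R^3$ or $\Omega=\T^3$ and
\begin{gather*}
Q(f)=\dv_v\int_{\R^3}a(v-v_*)\big[f_*(1-f_*)\nabla_vf-f(1-f)(\nabla_vf)_*\big]\rmd v_*,\\
a(z)=|z|^\g\big(|z|^2\,\mathrm{Id}-z\otimes z\big).
\end{gather*}
A star denotes evaluation at $(t,x,v_*)$. The exponent associated with
an interaction potential $r^{-\alpha}$ is $\g=1-4/\alpha$. Thus
$\g=-3$ is the Coulomb potential and $\g=-1$ is the inverse-square
potential.

For the spatially homogeneous theory of \eqref{eq:lfd} we refer to
\cite{Ba,ABDL,GGZ}. In the inhomogeneous case, global weak solutions
were constructed by Sampaio \cite{Sa}. The work closest to ours is that
of Golding and Henderson \cite{GH}, who obtained global smooth
solutions on the torus for large data when $\g=-3$. That exponent is
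special. Particles which fill a velocity ball of radius $R$ collide at
a rate of order $R^{3+\g}$, so for $\g=-3$ the bound $f\le1$ controls
the collision frequency, and a comparison argument propagates decay in
$v$. As pointed out in \cite{GH}, for $\g>-3$ this argument needs a
bound on $\sup|v|^{3+\g}f$, which the exclusion principle does not
give. The local mass and energy could then blow up while $f$ stays
bounded. Such implosions are conjectured in \cite{GH} for sufficiently
hard potentials, and the range of $\g$ in which the exclusion principle
yields global regularity is posed there as an open problem.

We prove that this range contains
$$
-3<\g\le-1\quad\text{if }\Omega=\R^3,\qquad\qquad
-3<\g<-\tfrac43\quad\text{if }\Omega=\T^3
$$
(Theorem \ref{t:global}). In the whole space, this covers all
inverse-power potentials with $1<\alpha\le2$. The initial datum is any
measurable, rapidly decreasing function with values in $[0,1]$ which
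stays away from $0$ and $1$ on compact sets. For every soft potential
$-3<\g<0$ we show, in addition, that a solution can break down only if
one of its moments $\iint|v|^kf\rmd x\rmd v$ does (Theorem
\ref{t:cont}).

Our second result concerns large times. If $\Omega=\R^3$ and
$-7/5<\g\le-1$, then every solution satisfies
$$
\sup_x\int_{\R^3}f(t,x,v)\rmd v\le\frac{C}{(1+t)^3},\qquad
f(t,x+tv,v)\longrightarrow f_\infty(x,v)\quad\text{as }t\to\infty,
$$
with convergence in all polynomially weighted $L^p$ spaces, $p<\infty$
(Theorem \ref{t:scatter}). For the classical Landau equation with
$-2<\g<0$, behaviour of this type was proved by Luk \cite{Luk} for
data close to vacuum. Here there is no smallness assumption.

The proofs rest on two estimates. The first one says that fast
particles cannot stay dense for long. We quantify this with Serre's
compensated integrability \cite{Se}, applied to each dyadic shell of
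velocities, and obtain an inequality which produces a moment of order
$k+\theta$ from a moment of order $k$. The induction starts from the
conservation of energy. Serre already applied his theory to kinetic
equations, and Wang \cite{Wa} has used it for density and moment
estimates in the Vlasov-Poisson system. The difficulty in our setting
is that a shell satisfies no conservation law, since it exchanges mass
and momentum with all the others.

The second estimate passes from moments integrated in $x$ to pointwise
decay in $v$. The De Giorgi theory for kinetic equations \cite{GIMV}
requires a lower bound on the diffusion matrix. The available lower
bounds \cite{HST,GH} depend in turn on the upper bounds that we want to
prove. We avoid this circle by using no lower bound at all. Where the
diffusion is weak, so are the errors it causes. The friction, which can
be strong where the diffusion vanishes, has a favourable sign against a
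barrier that is singular on an expanding sphere. A related sign is at
the heart of the comparison argument in \cite{GH}.

We do not claim that the exponents $-1$ and $-4/3$ are optimal. The
scaling of \eqref{eq:lfd} which preserves the bound $f\le1$ makes the
energy subcritical for $\g<-1/3$, and our moment estimate does not
cover the remaining part of that range. Uniqueness is not discussed;
all our estimates hold for every solution in the class defined below.

Section 2 contains the local theory, the two estimates and the global
existence theorem. In Section 3 a projective change of variables turns
$t=\infty$ into a finite time, at which the same two estimates apply.
The dispersive inequality is proved in the Appendix.

\section{Global Existence of Solutions}

Throughout the paper $-3<\g<0$. We write $F=f(1-f)$, $z=v-v_*$,
$\calT=\p_t+v\cdot\nabla_x$, $\br{v}^2=1+|v|^2$ and
$\br{x,v}^2=1+|x|^2+|v|^2$. On the torus, $\br{x,v}$ stands for
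$\br v$. Derivatives without a subscript act on $v$. With
$$
A=a*F,\qquad b=b[f]=-2\int|z|^\g z\,f_*\rmd v_*,\qquad
c=c[f]=-\dv\,b=2(3+\g)\int|z|^\g f_*\rmd v_*,
$$
we have $\dv A=b[F]$ and
\begin{equation}\label{eq:forms}
Q(f)=\dv(A\nabla f-Fb)=A:D^2f+B\cdot\nabla f+cF,\qquad B=\dv A-(1-2f)b .
\end{equation}
In view of Section 3 we allow a collision frequency $\kappa$, a smooth
positive function on a time interval $I=[t_0,t_1]$ or $I=[t_0,t_1)$:
\begin{equation}\label{eq:kappa}
\calT f=\kappa(t)\,Q(f),\qquad K(t):=\int_{t_0}^t\kappa(s)\rmd s .
\end{equation}

A measurable function $f_0:\Omega\times\R^3\to[0,1]$ is called
\emph{admissible} if $\br{x,v}^qf_0$ is bounded for every $q$ and
$f_0(1-f_0)$ has a positive lower bound on every compact set. A
\emph{solution} on $I$ is a distributional solution, weakly continuous
in time, such that $\nabla f\in L^2_{loc}(I\times\Omega\times\R^3)$ and
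$f(t)$ is admissible, uniformly for $t$ in compact subsets of $I$. We
set
$$
N(t)=1+\|\br v^6f(t)\|_\infty,\qquad M_k(t)=\iint|v|^kf(t)\rmd x\rmd v .
$$
Splitting the convolutions at $|z|=\br v/2$ gives
\begin{equation}\label{eq:coef}
A\ge0,\qquad \br v^{-2}|A|+\br v^{-1}(|b|+|B|)+|c|\le CN\br v^\g .
\end{equation}

\subsection{Local Existence}

This subsection and the next one adapt known arguments
\cite{CSS,HS,HST,GH} to our setting.

\begin{lemma}[Barriers]\label{l:barrier}
Let $I$ be bounded and $\kappa\in L^1(I)$. Let $0\le f\le1$ be a
classical solution of $\calT f=\kappa(A:D^2f+B\cdot\nabla f+cF)$ on
$I$, with $f(t_0)$ admissible, where $A,B,c$ are any coefficients
satisfying \eqref{eq:coef} with a constant $N$. Then:
\begin{itemize}
\item[(i)] for $q\ge0$, the suprema of $\br v^qf(t)$ and
$\br{x-tv,v}^qf(t)$ are at most $e^{CNK(t)}$ times their initial
values, where $C$ depends on $q$ and, for the second weight, on $I$;
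\item[(ii)] on each compact subset of $\Omega\times\R^3$, $F(t)$ has a
positive lower bound which depends only on that set, on $N$, $I$,
$\|\kappa\|_1$ and on the local lower bounds of $F(t_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Both weights are annihilated by $\calT$. By \eqref{eq:coef}, their
inverses multiplied by $e^{CNK}$ are supersolutions. The comparison
principle holds in the unbounded domain because
$e^{CNK}\br{x-tv,v}^2$ is a supersolution too. This proves (i).

For (ii), extend $f$ periodically if $\Omega=\T^3$ and let
$$
\psi=1-\frac{K(t)}{2\|\kappa\|_1}-\frac{|x-tv|^2+|v|^2}{r^2}.
$$
On $\{\psi>0\}$ we have $|A:D^2\psi+B\cdot\nabla\psi|\le
CN(r^\g+r^{-1})$, which is less than $1/(2\|\kappa\|_1)$ for large $r$.
Hence $\delta e^{-CNK}\psi$ is a subsolution there of the linear
equations satisfied by $f$ and by $1-f$. It lies below both functions
at time $t_0$ if $\delta=\delta(r)$ is small, and therefore at all
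later times.
\end{proof}

\begin{theorem}[Local Existence]\label{t:local}
For every admissible $f_0$, equation \eqref{eq:lfd} has a solution on
$[0,c_0/N(0)]$ with $f(0)=f_0$, where $c_0>0$ depends only on $\g$.
\end{theorem}

\begin{proof}
For $h>0$ let $f^h(t)$, $t\le0$, be a mollification of $f_0$ at scale
$h$. For $t>0$ we solve
$$
\calT f^h=A^h:D^2f^h+B^h\cdot\nabla f^h+c^hf^h(1-f^h).
$$
Here the coefficients are those of \eqref{eq:forms}, computed from
$f^h(t-h)$, and both this function and the resulting coefficients are
cut off smoothly for $|v|\ge1/h$. On each time step of length $h$, and
in the variables $(x-tv,v)$, this is a degenerate parabolic equation
with given coefficients, bounded together with all their derivatives in
$(x,v)$. The linear theory \cite{OR}, Picard iteration for the reaction
term and the maximum principle give a solution with values in $[0,1]$
and bounded derivatives in $(x,v)$.

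By Lemma \ref{l:barrier} and induction on the steps,
$1+\|\br v^6f^h(t)\|_\infty\le CN(0)$ for $t\le c_0/N(0)$, and $f^h(t)$
is admissible uniformly in $t$ and $h$. In particular $A^h$ is
uniformly elliptic on compact sets for small $h$. Since $\dv A^h$ is
locally bounded, we can write the equation in divergence form. The
local energy estimate bounds $\nabla f^h$ in $L^2_{loc}$, and the
H\"older estimate (H) recalled below makes $f^h$ locally equicontinuous
for $t>0$. Along a subsequence, $f^h$ and the coefficients converge
locally uniformly for $t>0$, and $\nabla f^h$ converges weakly. The
limit is the desired solution.
\end{proof}

\subsection{Estimates on Derivatives}

We use two interior estimates for weak solutions of linear kinetic
equations with a uniformly elliptic matrix $A$ and a bounded drift $B$.
\begin{itemize}
\item[(H)] If $\calT u=\dv(A\nabla u)+B\cdot\nabla u+s$, then $u$ is
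H\"older continuous, with an exponent depending only on the bounds for
the coefficients and a norm controlled by $\|u\|_\infty+\|s\|_\infty$
\cite{GIMV}.
\item[(S)] If $\calT u=A:D^2u+B\cdot\nabla u+s$ with $A,B,s$ H\"older
continuous and $\dv A$ bounded, then $u\in C^{2/3}$ and $\nabla u$,
$D^2u$ are H\"older continuous. Their norms are controlled by
$\|u\|_\infty$ and the H\"older norm of $s$ \cite{HS,IM}.
\end{itemize}

\begin{proposition}[Smoothness]\label{p:smooth}
Every solution of \eqref{eq:lfd} is of class $C^\infty$ for $t>t_0$.
\end{proposition}

\begin{proof}
Let $(t,x)$ range over a compact set with $t>t_0$. The decay of $f$ and
the lower bound for $F$ on $\{|v_*|\le1\}$ show that
$$
A\xi\cdot\xi=\int|z|^\g|z\times\xi|^2F_*\rmd v_*
\quad\text{is comparable to}\quad\br v^\g\big(|\xi|^2+|v\times\xi|^2\big).
$$
As in \cite{CSS}, near a velocity $v_0$ we make a Galilean shift and a
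linear change $(x,v)\mapsto(Lx,Lv)$ which normalizes this quadratic
form, followed by a kinetic dilation by a power of $\br{v_0}$. The
ellipticity constants become independent of $v_0$. Hence (H) and (S)
apply with fixed exponents and with constants that are polynomial in
$\br{v_0}$.

Let $\calY^\alpha$ consist of the functions whose $C^\alpha$ norm on a
compact $(t,x)$-set times $\{|v-v_0|\le1\}$ decays faster than any
power of $|v_0|$, and let $\calY=\bigcup_{\alpha>0}\calY^\alpha$. By
(H), $f\in\calY$. The coefficients are then H\"older continuous with
polynomial bounds, and (S) gives $f\in\calY^{2/3}$ and
$\nabla f,D^2f\in\calY$.

Assume that the same holds for all derivatives of $f$ in $(t,x)$ of
order at most $n$, and let $u$ be one of order $n$. An increment
$\delta_h$ in $(t,x)$ commutes with $\calT$. By the Leibniz rule,
$|h|^{-1/2}\delta_hu$ solves the equation in (S) with a source bounded
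in some $\calY^\alpha$, so it is bounded in $\calY^{2/3}$. The second
differences of $u$ are thus $O(|h|^{7/6})$, whence
$\nabla_{t,x}u\in\calY$. We may now apply (S) to $|h|^{-1}\delta_hu$,
which completes the induction. Finally, regularity in $v$ follows from
the elliptic Schauder estimates, applied to the equation and its
derivatives in $(t,x)$.
\end{proof}

\begin{lemma}[Continuity in Time]\label{l:trace}
Let $f$ be a solution of \eqref{eq:kappa} which is smooth for $t>t_0$.
Then $f\in C(I;L^2)$. If moreover $I=[t_0,t_1)$ is bounded,
$\kappa\in L^1(I)$ and $\sup_IN<\infty$, then $f(t)$ is admissible
uniformly in $I$, and $f(t,x+tv,v)$ converges in $L^2$ as $t\to t_1$.
\end{lemma}

\begin{proof}
We prove the second assertion; the first follows in the same way on
compact subintervals. Uniform admissibility is Lemma \ref{l:barrier}.
It therefore suffices to consider $u=\zeta(x,v)f(t,x+tv,v)$ with
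$\zeta\in C_c^\infty$. Put $D_t=\nabla_v-t\nabla_x$. Since $A$ is
locally elliptic, uniformly in $I$, the local energy estimate gives
$$
\p_tu=\kappa\,(D_t\cdot J+S),\qquad D_tu,\ J,\ S\in L^2(\kappa\rmd t\rmd x\rmd v).
$$
Take the Fourier transform in $(x,v)$, with dual variables $(k,\eta)$.
For almost every $(k,\eta)$, the function $\p_t\hat u$ is integrable on
$I$, so $\hat u$ is continuous on $\bar I$. Moreover
$$
\big|\p_t|\hat u|^2\big|\le2\kappa\big(|\eta-tk|\,|\hat u|\,|\hat J|+|\hat u|\,|\hat S|\big),
$$
and the right-hand side is integrable in $(t,k,\eta)$. Thus
$\sup_t|\hat u|^2$ is integrable, and we conclude by dominated
convergence.
\end{proof}

\subsection{Propagation of Moments}

In this subsection and the next, $f$ is a smooth solution of
\eqref{eq:kappa}. Integration by parts and an exchange of $v$ and $v_*$
give, for a test function $\xi(v)$,
\begin{equation}\label{eq:weak}
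\begin{gathered}
\int\xi\,Q(f)\rmd v=\iint fF_*\,\Lambda_\xi\rmd v\rmd v_*,\\
\Lambda_\xi(v,v_*)=a(z):D^2\xi(v)-2|z|^\g z\cdot\big(\nabla\xi(v)-\nabla\xi(v_*)\big).
\end{gathered}
\end{equation}
Since $f$ decreases rapidly, the resulting balance law extends to $C^2$
test functions of polynomial growth. As $\Lambda_{|v|^2}=0$, the energy
$M_2$ is constant.

\begin{lemma}\label{l:povzner}
Let $\ell>2$ and $\xi=|v|^\ell$. Then
$$
\Lambda_\xi(v,v_*)\le C_\ell\,|z|^{\g+2}\min(|v|,|v_*|)\max(|v|,|v_*|)^{\ell-3}.
$$
\end{lemma}

\begin{proof}
We always have $|\Lambda_\xi|\lesssim|z|^{\g+2}\max(|v|,|v_*|)^{\ell-2}$,
which suffices if $|v|$ and $|v_*|$ are comparable. If $|v|/|v_*|$ is
small, the first term of $\Lambda_\xi$ is $O(|v_*|^{\g+2}|v|^{\ell-2})$
and the second is at most $-|v_*|^{\g+\ell}$, so $\Lambda_\xi\le0$. If
$|v_*|/|v|$ is small, we use
$\Lambda_\xi(v,0)=2\ell|v|^{\g+\ell}-2\ell|v|^{\g+\ell}=0$ and
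$|\nabla_{v_*}\Lambda_\xi|\lesssim|v|^{\g+\ell-1}$.
\end{proof}

We now assume
\begin{equation}\label{eq:range}
\Omega=\R^3\ \text{ and }\ -3<\g\le-1,\qquad\text{or}\qquad
\Omega=\T^3\ \text{ and }\ -3<\g<-\tfrac43 .
\end{equation}
We put $(\g_0,s)=(-1,\frac12)$ in the first case and
$(\g_0,s)=(\max\{\g,-\frac32\},1)$ in the second. In both cases
$\delta_0:=-\g_0-s-\frac13$ is positive, $\g_0\le-1$, and
\begin{equation}\label{eq:kernel}
|z|^{\g+2}\le|z|^{-1}\one_{|z|\le1}+|z|^{\g_0+2}.
\end{equation}

\begin{proposition}[Gain of Moments]\label{p:moments}
Assume \eqref{eq:range}, and let $k\ge2$ and
$0<\theta\le\min\{\delta_0/2,1/(6k)\}$. Let $I=[t_0,t_1]$ have length
at most $1$. Suppose that on $I$
$$
\kappa(t)\le\eta\le C_0,\qquad M_k(t)\le M\le C_0 .
$$
Then $M_{k+\theta}(t_1)\le M_{k+\theta}(t_0)+C\eta M$, where $C$
depends only on $\g$, $k$, $\theta$ and $C_0$.
\end{proposition}

\begin{proof}
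The letters $R,R'$ denote powers of $2$. Let
$\rho_1=\int_{|v|<2}f\rmd v$ and $\rho_R=\int_{R\le|v|<2R}f\rmd v$ for
$R\ge2$, and set
$$
P(R,R')=\int_I\int_\Omega\rho_R\,\rho_{R'}\rmd x\rmd t .
$$
The exclusion principle gives $\rho_{R'}\lesssim R'^3$. Therefore
\begin{equation}\label{eq:pauli}
P(R,R')\lesssim MR^{-k}R'^3,\qquad R\ge2,\ R'\ge1 .
\end{equation}

\emph{Step 1: dispersion.} Let $\sigma=\frac{4k}3-1-s$, which is
positive. We claim that
\begin{equation}\label{eq:disp}
P(R,R')\lesssim M(RR')^{-\sigma/2},\qquad R,R'\ge2 .
\end{equation}
The number $Z=M^{-1}\sup_{R\ge2}R^\sigma P(R,R)$ is finite because $f$
decreases rapidly. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:cs}
P(R,R')\le ZM(RR')^{-\sigma/2},\qquad R,R'\ge2,
\end{equation}
so we have to bound $Z$.

Let $R\ge4$. Take a smooth $0\le\zeta\le1$ equal to $1$ on
$\{1\le|v|\le2\}$ and supported in $\{\frac12<|v|<4\}$. We apply
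Proposition \ref{p:serre} to $u=\zeta(v/R)f$, whose mass is
$O(MR^{-k})$. Its sources are given by \eqref{eq:weak} with test
functions $\xi$ such that $|D^2\xi|\lesssim R^{-2}$. For these,
$|\Lambda_\xi|\lesssim R^{-2}|z|^{\g+2}$, and $\Lambda_\xi=0$ unless
$v/R$ or $v_*/R$ lies in the support of $\zeta$. Since $f\le1$, the
first term in \eqref{eq:kernel} contributes $O(MR^{-k-2})$. Recalling
that $s=1$ on the torus, we obtain
\begin{gather*}
P(R,R)\lesssim R^{1-k/3}\big(MR^{s-k}+S_R\big),\\
S_R=R^{-2}\sum_{R/2\le\tilde R\le2R}\ \sum_{R'\ge1}\max(R,R')^{\g_0+2}P(\tilde R,R').
\end{gather*}
We divide the sum over $R'$ into four parts.
\begin{itemize}
\item For $R'\le R^{1/2}$, \eqref{eq:pauli} gives the bound
$MR^{\g_0+3/2-k}\le MR^{s-k}$.
\item For $R^{1/2}<R'\le R$, \eqref{eq:cs} gives
$$
ZMR^{\g_0-3\sigma/4}=ZMR^{\g_0+3(1+s)/4-k}\le ZMR^{s-k-3/8}.
$$
\item For $R<R'\le R^{5/2}$, \eqref{eq:cs} bounds each term by
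$ZMR^{\g_0-\sigma}(R'/R)^{\g_0+2-\sigma/2}$. As $k\ge2$, we have
$\g_0-\sigma\le s-k-\frac23$ and $\g_0+2-\frac\sigma2\le\frac5{12}$. The
sum is therefore $O(ZMR^{s-k-1/24})$.
\item For $R'>R^{5/2}$, \eqref{eq:pauli} with the two shells exchanged
gives
$$
MR\sum_{R'>R^{5/2}}R'^{\,\g_0+2-k}\lesssim MR^{7/2-5k/2}\le MR^{s-k}.
$$
\end{itemize}
Altogether, $M^{-1}R^\sigma P(R,R)\le C(1+ZR^{-1/24})$. We use this for
those $R$ with $CR^{-1/24}\le\frac12$, and \eqref{eq:pauli} for the
finitely many others. It follows that $Z\le C+Z/2$, which proves
\eqref{eq:disp}.

\emph{Step 2: the higher moment.} We use Lemma \ref{l:povzner} with
$\ell=k+\theta$, together with $fF_*\le ff_*$. Consider first the pairs
with $|v|,|v_*|<2$. Integrating in the slower velocity and using
$f\le1$, we bound their contribution by
$$
C\eta\int_I\iint_{|v|<2}|v|^{\ell+3+\g}f\lesssim\eta M .
$$
For the other pairs, let $R\ge2$ be the shell of the faster particle
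and $R'\le R$ that of the slower one. By \eqref{eq:kernel},
$$
M_\ell(t_1)-M_\ell(t_0)\lesssim\eta M+\eta\sum_{R\ge2}\Big(MR^{\theta-2}
+\sum_{R'\le R}R^{\ell+\g_0-1}R'\,P(R,R')\Big).
$$
By \eqref{eq:pauli}, the terms with $R'\le R^{1/2-\theta}$ add up to
$O(MR^{\g_0+1-3\theta})=O(MR^{-3\theta})$. By \eqref{eq:disp}, each of
the remaining terms is at most a constant times
$$
MR^{\ell+\g_0-1-\sigma/2}R'^{\,1-\sigma/2},
$$
which is monotone in $R'$. At $R'=R$ it equals
$MR^{\theta+k+\g_0-\sigma}\le MR^{\theta-\delta_0}$. At
$R'=R^{1/2-\theta}$ the exponent of $R$ is
$$
\theta+\Big(\g_0-\frac12+\frac{3(1+s)}4\Big)+\theta\Big(\frac\sigma2-1\Big)
\le\theta-\frac13+\theta k\le-\frac1{12}.
$$
There are $O(\log R)$ such terms, so the sum over $R$ converges.
\end{proof}

\subsection{Pointwise Bounds}

The next result holds for all $-3<\g<0$ and on both domains.

\begin{proposition}[From Moments to Pointwise Decay]\label{p:pointwise}
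Let $f$ be a smooth solution of \eqref{eq:kappa} on a bounded interval
$I=[t_0,t_1)$, with $\kappa\in L^2(I)$. If $\sup_IM_k<\infty$ for every
$k\ge0$, then $\sup_IN<\infty$.
\end{proposition}

\begin{proof}
Put $m(t,x)=\int\br v^3f\rmd v$. From $f\le1$ we get
$m\lesssim r^6+r^{3-k}\int\br v^kf\rmd v$ for all $r\ge1$ and $k\ge3$.
Hence $m$ is bounded in $L^\infty(I;L^p(\Omega))$ for every
$1\le p<\infty$, and
\begin{equation}\label{eq:allp}
\sup_{t\in I}\iint(1+m+|v|)^pf\rmd x\rmd v<\infty\qquad\text{for every }p .
\end{equation}

\emph{Step 1: the barrier.} Let $R$ be large, to be fixed at the end,
and define
$$
d=|v|-R-K(t),\qquad w=R^{-5},\qquad g=R^{-40}e^{K(t)}d^{-6}\quad\text{for }d>0 .
$$
Then $g\lesssim R^{-10}$ on $\{d\ge w\}$, and
$\calT g=\kappa g(1+6/d)$. Since $f(t_0)$ decreases rapidly,
$f(t_0)\le g(t_0)$ on $\{d>0\}$ for large $R$. We split $f$ into an
interior part, a small part and an excess:
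$$
f^{in}=f\one_{d\le0},\qquad f^{ex}=(f-2g)_+\one_{d>2w},\qquad
f^{sm}=f-f^{in}-f^{ex}.
$$
We write $b^{in}=b[f^{in}]$, $c^{in}=c[f^{in}]$ and so on, and
$b^0=b^{in}+b^{sm}$. Our aim is to show that $f^{ex}=0$.

For $\lambda\in[1,2]$ put $l=\lambda g$ and $L=l(1-l)$. We claim that,
for large $R$,
\begin{align}
(1-f-l)\,b^0\cdot\frac v{|v|}&\le1&&\text{on }\{w\le d\le2w\},\label{eq:sign1}\\
l\Big(1+\frac6d\Big)+\dv(Lb^0)&\ge0&&\text{on }\{d\ge w\}.\label{eq:sign2}
\end{align}
The small part satisfies $0\le f^{sm}\le1$ and
$\int\br vf^{sm}\rmd v\lesssim R^{-2}$. Consequently
$$
|b^{sm}|\lesssim R^{-2/3}+R^{-2}\br v,\qquad
c^{sm}\lesssim R^{-2(3+\g)/3}+R^{-2}.
$$
For large $R$ this gives $|b^{sm}|\le(1+d)/12$ and $c^{sm}\le\frac12$ on
$\{d\ge w\}$. Thus the part of \eqref{eq:sign1} due to $b^{sm}$ is at
most $\frac12$, and $\dv(Lb^{sm})\ge-l(1+6/d)$.

If $v_*$ lies in the support of $f^{in}$, then $z\cdot v/|v|\ge d$. In
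particular $b^{in}\cdot v\le0$. As $1-f-l\ge-l$, the part of
\eqref{eq:sign1} due to $b^{in}$ is at most $l|b^{in}|\lesssim
R^{-10}R^4$. Finally, since $l\le\frac14$,
$$
\dv(Lb^{in})=(1-2l)\nabla l\cdot b^{in}-Lc^{in}
\ge\big[12(1-2l)-2(3+\g)\big]\,l\int|z|^\g f^{in}_*\rmd v_*\ge0 .
$$
This proves the claim.

\emph{Step 2: level sets.} For $n\ge0$ let
\begin{gather*}
\lambda_n=2-2^{-n},\qquad E_n=\{d>\lambda_nw,\ f>\lambda_ng\},\\
H=|A|+|\dv A|+|b^{ex}|+c^{ex},\qquad
X_n=\int_I\kappa\iint H\one_{E_n}\rmd x\rmd v\rmd t .
\end{gather*}
Both $H$ and $|b|$ are $O((1+m)\br v^2)$, and
$\one_{E_0}\le R^{40}\br v^6f\one_{|v|\ge R}$. By \eqref{eq:allp},
\begin{equation}\label{eq:X0}
X_n\le X_0\le C_jR^{-j}\qquad\text{for every }j .
\end{equation}
We take $R$ so large that $X_0\le1$. The symbol $\lesssim_n$ will mean
an inequality up to a factor $C(2^nR)^C$, with $C$ independent of $n$
and $R$.

Let $\chi=\chi(d)$ be smooth and nondecreasing, equal to $0$ for
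$d\le\lambda_nw$ and to $1$ for $d\ge\lambda_{n+1}w$, with
$|\chi'|+|\chi''|\lesssim_n1$. Let $\omega\lesssim2^n$ be a smooth
probability density on $(\lambda_n,\lambda_{n+1})$, compactly supported
and symmetric about the midpoint. Put
$\beta(r)=\int\omega(\lambda)(r-\lambda)_+\rmd\lambda$ and
$$
u=\chi\,g\,\beta(f/g)=\int\omega(\lambda)\,\chi\,(f-\lambda g)_+\rmd\lambda .
$$
The function $u$ is smooth and vanishes at $t=t_0$. It has compact
support in $(x,v)$, locally uniformly in time, and
\begin{equation}\label{eq:u}
f^{ex}\le u\le f,\qquad\one_{E_{n+1}}\lesssim_n\br v^6u .
\end{equation}

Let $y=f-l$. As $F-L=y(1-f-l)$, equation \eqref{eq:kappa} reads
$$
\kappa^{-1}\calT y=\dv(A\nabla y)-\dv\big(y(1-f-l)b\big)+\dv(A\nabla l)-\dv(Lb)-l\Big(1+\frac6d\Big).
$$
We multiply by $\chi\one_{y>0}$, as in Kru\v{z}kov's entropy
inequalities, and average in $\lambda$ with the weight $\omega$. After
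this averaging the computation is just the chain rule for $u$. Since
$\calT\chi=-\kappa\chi'$, we find, for every $\xi(v)$ which is bounded
together with two derivatives,
\begin{equation}\label{eq:level}
\int\xi\,\calT u\rmd v=\kappa\int\big[-\xi\,(\calD+\calN)+\mathcal E_\xi\big]\rmd v .
\end{equation}
Here, with a bar denoting the average in $\lambda$,
\begin{align*}
\calD&=\chi\,g\,\omega(f/g)\,A\nabla(f/g)\cdot\nabla(f/g),\\
\calN&=\overline{\chi'y_+\Big[1-(1-f-l)\,b^0\cdot\frac v{|v|}\Big]
+\chi\one_{y>0}\Big[l\Big(1+\frac6d\Big)+\dv(Lb^0)\Big]},\\
\mathcal E_\xi&=\overline{y_+\dv\big(A\nabla(\chi\xi)\big)
+\chi\xi\one_{y>0}\,\dv\big(A\nabla l-Lb^{ex}\big)}\\
&\qquad+\overline{y_+(1-f-l)\big(\xi\,b^{ex}\cdot\nabla\chi+\chi\,b\cdot\nabla\xi\big)} .
\end{align*}
Clearly $\calD\ge0$, and $\calN\ge0$ by \eqref{eq:sign1} and
\eqref{eq:sign2}. Moreover
$$
|\mathcal E_\xi|\lesssim_n\|\xi\|_{C^2}H\one_{E_n}+|\nabla\xi|\,|b|\,u .
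$$
Choosing $\xi=1$ and integrating in $x$ and $t$, we get
\begin{equation}\label{eq:energy}
\sup_I\|u(t)\|_1+\int_I\kappa\iint(\calD+\calN)\lesssim_nX_n .
\end{equation}

If $X_n=0$ for some $n$, then $f^{ex}=0$. Otherwise, let $\e>0$ be a
small number depending only on $\g$, and put
$$
V=X_n^{-\e}\ge1,\qquad \tilde X=X_n^{1-\e/2}\ge X_n .
$$
H\"older's inequality, \eqref{eq:allp}, \eqref{eq:u} and
\eqref{eq:energy} give
\begin{equation}\label{eq:weights}
\sup_I\iint(1+m+|v|)^{10}u\rmd x\rmd v\lesssim_n\tilde X .
\end{equation}
Consequently, the $L^1_{t,x}$ norm of \eqref{eq:level} is
$\lesssim_n\|\xi\|_{C^2}\tilde X$. Applying Proposition \ref{p:serre} to
$u$ multiplied by a smooth cut-off in $v$, we obtain
\begin{equation}\label{eq:gain}
\int_I\int_\Omega\Big(\int_{|v|\le W}u\rmd v\Big)^2\rmd x\rmd t\lesssim_nW^2\tilde X^{4/3},\qquad W\ge1 .
\end{equation}

\emph{Step 3: the nonlinear recursion.} Let $\delta=V^{-J}$, where $J$
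is large and depends only on $\g$. Put $\rho=\int u\rmd v$ and
$\phi=\int\br v^2F\rmd v$. We divide the integral defining $X_{n+1}$
into four regions. In the last three we have $m\le V$ and $|v|\le V$,
so that $H\lesssim V^3$.

(a) \emph{The region where $m>V$ or $|v|>V$.} By \eqref{eq:u} and
\eqref{eq:weights}, it contributes $\lesssim_nV^{-1}\tilde X$.

(b) \emph{The region where $\rho>\delta$.} Let
$\calO_t=\{x:m\le V,\ \rho>\delta\}$. On this set
$\int_{|v|\le W}u\rmd v\ge\delta/2$ for $W=2V/\delta$. By
\eqref{eq:gain} and \eqref{eq:energy},
$$
\int_I|\calO_t|\rmd t\lesssim_nW^2\delta^{-2}\tilde X^{4/3},\qquad
\sup_I|\calO_t|\lesssim_n\delta^{-1}\tilde X .
$$
The contribution is thus at most
$$
CV^6\|\kappa\|_2\Big(\int_I|\calO_t|^2\rmd t\Big)^{1/2}\lesssim_nV^{7+3J}\tilde X^{7/6}.
$$

(c) \emph{The region where $\rho\le\delta$ and $\phi\le V^{-3}$.} Here
all the coefficients in $H$ are small. Indeed, separating $|z|\le1$
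from $|z|>1$ and using $F\le1$ and $f^{ex}\le u\le1$, we find
$$
|A|+|\dv A|\lesssim\phi^{1/3}+V^2\phi,\qquad
|b^{ex}|+c^{ex}\lesssim\rho^{(3+\g)/3}+V\rho^{2/3}m^{1/3}.
$$
Hence $H\lesssim V^{-1}$ if $J$ is large. By \eqref{eq:u} and
\eqref{eq:weights}, the contribution is $\lesssim_nV^{-1}\tilde X$.

(d) \emph{The region where $\rho\le\delta$ and $\phi>V^{-3}$.} Here $A$
is elliptic. Since $m\le V$, at least half of $\phi$ comes from
$|v_*|\le2V^4$, so $\int_{|v_*|\le2V^4}F_*\rmd v_*\gtrsim V^{-11}$. As
$F\le1$, at least half of this mass lies at distance $\gtrsim V^{-8}$
from any given line. In
$A\xi\cdot\xi=\int|z|^\g|z\times\xi|^2F_*\rmd v_*$ we take the line
through $v$ with direction $\xi$, and get $A\gtrsim V^{-39}\,\mathrm{Id}$
for $|v|\le V$.

The function $h=\chi\beta'(f/g)$ vanishes on $\{|v|\le1\}$, equals $1$
on $E_{n+1}$, and satisfies
$A\nabla h\cdot\nabla h\lesssim_n\br v^6\calD+H\one_{E_n}$. Let
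$e(t,x)$ be the measure of $\{v:|v|\le V,\ (t,x,v)\in E_{n+1}\}$. The
Poincar\'e-Sobolev inequality on the ball $\{|v|\le V\}$ gives
$$
e^{1/3}\le\|h\|_{L^6(|v|\le V)}^2\lesssim_nV^{C_1}\int\big(\calD+H\one_{E_n}\big)\rmd v,
$$
with an absolute constant $C_1$. On the other hand,
$e\lesssim_nV^6\delta$ by \eqref{eq:u}. Writing $e=e^{2/3}e^{1/3}$ and
using \eqref{eq:energy}, we bound the contribution by
$V^{7+C_1}\delta^{2/3}X_n$. This is at most $V^{-1}\tilde X$ if $J$ is
large.

We fix $J$, and then $\e$ so small that
$V^{7+3J}\tilde X^{7/6}\le X_n^{1+\e/2}$. Since
$V^{-1}\tilde X=X_n^{1+\e/2}$, the four cases give
$$
X_{n+1}\le C(2^nR)^CX_n^{1+\e/2}.
$$
By \eqref{eq:X0}, we can choose $R$ so large that this recursion forces
$X_n\to0$ at a doubly exponential rate. Then \eqref{eq:u} and
\eqref{eq:energy} imply $f^{ex}=0$. Thus $f\le2g$ on $\{d>2w\}$, while
$f\le1$ on the remaining bounded set of velocities.
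\end{proof}

\subsection{Global existence}

Theorem \ref{t:local} can be applied repeatedly, on time steps of
length $c_0/N$. The concatenation of the resulting solutions is a
solution, and it is smooth for $t>0$ by Proposition \ref{p:smooth}. If
$N$ is bounded on $[0,T)$, this procedure goes past $T$. Proposition
\ref{p:pointwise}, applied from a positive time on, therefore gives the
following criterion.

\begin{theorem}[Continuation]\label{t:cont}
Let $-3<\g<0$, let $\Omega=\R^3$ or $\T^3$, and let $f$ be a solution
of \eqref{eq:lfd} on $[0,T)$ with $T<\infty$. If
$\sup_{t<T}\iint|v|^kf(t)\rmd x\rmd v<\infty$ for every $k\ge2$, then
$f$ extends to a solution beyond $T$.
\end{theorem}

Indeed, the mass is conserved, so all the moments are bounded. Then $N$
is bounded, $f(T)$ exists and is admissible by Lemma \ref{l:trace}, and
we restart from it.

\begin{theorem}[Global Existence]\label{t:global}
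Let $\Omega=\R^3$ and $-3<\g\le-1$, or let $\Omega=\T^3$ and
$-3<\g<-4/3$. For every admissible $f_0$, equation \eqref{eq:lfd} has a
solution
$$
f\in C([0,\infty);L^2(\Omega\times\R^3))\cap C^\infty((0,\infty)\times\Omega\times\R^3)
$$
with $f(0)=f_0$. It satisfies $0<f<1$, and $\br{x,v}^qf$ is bounded on
bounded time intervals for every $q$. Moreover, every solution defined
on a bounded time interval extends to a global one.
\end{theorem}

\begin{proof}
Let $f$ be a solution on $[0,T)$ with $T<\infty$. The energy $M_2$ is
constant. Suppose that $M_k$ is bounded on $[0,T)$ for some $k\ge2$. We
apply Proposition \ref{p:moments} on compact subintervals of
$[\max\{T/2,T-1\},T)$ and find that $M_{k+\theta}$ is bounded, with
$\theta=\min\{\delta_0/2,1/(6k)\}$. The exponents obtained by iteration
tend to infinity. Hence all the moments are bounded, and so is $N$ by
Proposition \ref{p:pointwise}. By Theorem \ref{t:cont}, $f$ extends
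beyond $T$, and the time steps described above cannot accumulate at a
finite time. The remaining assertions are Proposition \ref{p:smooth}
and Lemma \ref{l:trace}.
\end{proof}

\begin{remark}
The proofs of Propositions \ref{p:moments} and \ref{p:pointwise} remain
valid if $F=f$, $L=l$ and $1-f-l$ is replaced by $1$, provided that
$f\le1$ is assumed. Thus, in the range \eqref{eq:range}, a smooth and
rapidly decreasing solution of the classical Landau equation cannot
lose its pointwise decay in $v$ in finite time while it stays bounded.
\end{remark}

\section{Asymptotic Behaviour}

From now on $\Omega=\R^3$, $-7/5<\g\le-1$, and $f$ is any global
solution of \eqref{eq:lfd}.

\subsection{Projective Variables}

We use the classical projective symmetry of free transport; see
\cite{Se2} for its relation to dispersive estimates. For $t\ge1$ put
$$
s=-\frac1t,\qquad X=\frac xt,\qquad Y=tv-x,\qquad\tilde f(s,X,Y)=f(t,x,v).
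$$
The map $(x,v)\mapsto(X,Y)$ preserves the Lebesgue measure, and
$X-sY=v$. We have $\p_t+v\cdot\nabla_x=t^{-2}(\p_s+Y\cdot\nabla_X)$.
The operator $Q$ commutes with translations and is homogeneous of
degree $3+\g$ under dilations of the velocity, so
$Q(f)=t^{-3-\g}Q(\tilde f)$. Hence $\tilde f$ is a smooth solution of
\begin{equation}\label{eq:proj}
\p_s\tilde f+Y\cdot\nabla_X\tilde f=|s|^{1+\g}\,Q(\tilde f),\qquad-1\le s<0 .
\end{equation}
This is \eqref{eq:kappa} with $\kappa(s)=|s|^{1+\g}$, which belongs to
$L^2(-1,0)$ but is unbounded if $\g<-1$.

\begin{lemma}[Uniform Moments]\label{l:unif}
For every $k\ge0$, the moment
$$
\tilde M_k(s)=\iint|Y|^k\tilde f\rmd X\rmd Y=\iint|x-tv|^kf\rmd x\rmd v
$$
is bounded on $[-1,0)$.
\end{lemma}

\begin{proof}
The moments $\tilde M_0$ and $\tilde M_2$ are constant. Assume that
$\tilde M_k\le C_0$ for some $k\ge2$. For $\tau=2^{-j}$, $j\ge0$, put
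$\lambda=\tau^{-3/8}\ge1$ and
$$
f_\tau(s,X,Y)=\tilde f(\tau s,\tau\lambda X,\lambda Y),\qquad-1\le s\le-\tfrac12 .
$$
This function solves \eqref{eq:kappa} with a collision frequency
bounded by
$$
\eta=2\tau^{2+\g}\lambda^{3+\g}=2\tau^{(7+5\g)/8}\le2 .
$$
Its moment of order $\ell$ is
$\tau^{-3}\lambda^{-6-\ell}\tilde M_\ell(\tau s)=\lambda^{2-\ell}\tilde M_\ell(\tau s)$.
In particular, its moment of order $k$ is at most
$\lambda^{2-k}C_0\le C_0$. Take
$\theta=\min\{1/(6k),(7+5\g)/6\}$. Proposition \ref{p:moments} gives,
for $-\tau\le s\le-\tau/2$,
$$
\tilde M_{k+\theta}(s)\le\tilde M_{k+\theta}(-\tau)+C\eta\lambda^\theta
\le\tilde M_{k+\theta}(-\tau)+C\tau^{(7+5\g)/16},
$$
with $C$ independent of $\tau$. The increments are summable over $j$
because $\g>-7/5$. Thus $\tilde M_{k+\theta}$ is bounded, and we
iterate.
\end{proof}

\subsection{Convergence to Free Transport}

\begin{theorem}[Decay and Scattering]\label{t:scatter}
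Let $\Omega=\R^3$ and $-7/5<\g\le-1$, and let $f$ be a global solution
of \eqref{eq:lfd} with admissible initial datum. For every $q\ge0$
there is $C_q$ such that, for all $t\ge0$,
\begin{equation}\label{eq:decay}
f(t,x,v)\le C_q\br{x-tv,v}^{-q},\qquad
\sup_x\int_{\R^3}\br v^qf(t,x,v)\rmd v\le\frac{C_q}{(1+t)^3}.
\end{equation}
Moreover, there is an admissible function $f_\infty$ such that
\begin{equation}\label{eq:scatter}
\lim_{t\to\infty}\big\|\br{x,v}^q\big(f(t,x+tv,v)-f_\infty(x,v)\big)\big\|_{L^p(\R^6)}=0
\end{equation}
for all $q\ge0$ and $1\le p<\infty$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:unif}, Proposition \ref{p:pointwise} applies to
\eqref{eq:proj}. Hence $\br Y^6\tilde f$ is bounded on $[-1,0)$. Lemma
\ref{l:barrier} then bounds $\br{X-sY,Y}^q\tilde f$ for every $q$. As
$X-sY=v$ and $Y=tv-x$, this is the first estimate in \eqref{eq:decay}
for $t\ge1$. For $t\le1$ it is part of the definition of a solution.
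The second estimate follows by integration, since
$\int\br{x-tv}^{-4}\rmd v=Ct^{-3}$.

Next, we have
$$
f(t,x+tv,v)=\tilde f(s,X+sY,Y)\qquad\text{with }X=v,\ Y=-x .
$$
By Lemma \ref{l:trace}, the right-hand side is admissible uniformly in
$s$ and converges in $L^2$ as $s\to0$. Its limit defines $f_\infty$.
Interpolation with \eqref{eq:decay} gives \eqref{eq:scatter}.
\end{proof}

\begin{remark}
For $\g=-1$, equation \eqref{eq:proj} coincides with \eqref{eq:lfd}. By
Theorem \ref{t:global}, $\tilde f$ extends smoothly across $s=0$, and
$f_\infty$ is of class $C^\infty$.
\end{remark}

\begin{remark}
In contrast with the Fokker-Planck equation of {\rm\cite{CLR}}, the
limit is not confined to a finite-dimensional family of equilibria. Let
$f_0$ be admissible and let $f^\lambda$ be a solution with datum
$f_0(x/\lambda,v)$. Then $f^\lambda(\lambda t,\lambda x,v)$ solves
\eqref{eq:kappa} with $\kappa=\lambda$ and datum $f_0$. Test this
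equation with $\varphi(x-tv,v)$, $\varphi\in C_c^\infty(\R^6)$, using
\eqref{eq:weak} for $t\le1$ and its version for \eqref{eq:proj}
afterwards. The collision term is bounded by means of $f\le1$ and the
conserved quantities $M_0$, $M_2$ and $\tilde M_2$. This gives
$$
\Big|\iint\big(f^\lambda_\infty(\lambda x,v)-f_0(x,v)\big)\varphi(x,v)\rmd x\rmd v\Big|\le C_\varphi\lambda .
$$
Thus, up to dilations in $x$, every admissible function is a weak limit
of scattering states.
\end{remark}

\appendix
\section{An $L^2$-bound for the Spatial Density}

We recall Serre's inequality \cite[Theorem 2.3]{Se} in the form that we
need. Let $U\subset\R^4$ be bounded, open and convex, and let
$\mathcal A$ be a $C^1$ field of symmetric positive semi-definite
$4\times4$ matrices on $\bar U$. Then
\begin{equation}\label{eq:ci}
\int_U(\det\mathcal A)^{1/3}\le C\Big(\|\mathcal A\,\vec n\|_{L^1(\p U)}+\|\mathrm{Div}\,\mathcal A\|_{L^1(U)}\Big)^{4/3},
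\end{equation}
where $\mathrm{Div}$ is the row-wise divergence and $C$ is an absolute
constant.

\begin{proposition}\label{p:serre}
Let $I$ be a bounded interval and let $0\le u\le1$ be a $C^1$ function
on $I\times\Omega\times\R^3$ which vanishes for $|v|>R$. Assume that
$$
\sup_I\|u(t)\|_1\le\mu,\qquad
\int_I\int_\Omega\Big|\int\Big(1,\frac vR\Big)\,\calT u\rmd v\Big|\rmd x\rmd t\le S .
$$
Then
$$
\int_I\int_\Omega\Big(\int u\rmd v\Big)^2\rmd x\rmd t\le CR\,\mu^{1/3}\big(\mu+S+\iota R|I|\mu\big),
$$
where $\iota=0$ if $\Omega=\R^3$ and $\iota=1$ if $\Omega=\T^3$.
\end{proposition}

\begin{proof}
We may assume that $I$ is compact. Let $\rho=\int u\rmd v$ and, in the
variables $(Rt,x)$,
$$
\mathcal A=\int\Big(1,\frac vR\Big)\otimes\Big(1,\frac vR\Big)\,u\rmd v .
$$
Then $|\mathcal A|\lesssim\rho$ and
$\mathrm{Div}\,\mathcal A=R^{-1}\int(1,v/R)\,\calT u\rmd v$. Where
$\rho>0$, let $\bar v$ and $\Sigma$ be the mean and the covariance
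matrix of the probability density $u/\rho$, so that
$\det\mathcal A=\rho^4R^{-6}\det\Sigma$. By Chebyshev's inequality, at
least half of the mass of $u$ lies in the ellipsoid
$\{\Sigma^{-1}(v-\bar v)\cdot(v-\bar v)\le6\}$. Since $u\le1$, it
follows that $\rho^2\lesssim\det\Sigma$. Therefore
$$
(\det\mathcal A)^{1/3}\gtrsim R^{-2}\rho^2 .
$$

Divide $I$ into $O(1+S/\mu+\iota R|I|)$ intervals $I'$, on each of
which the source has $L^1$ norm at most $\mu$ and $\iota R|I'|\le1$. On
each of them, apply \eqref{eq:ci} to $\zeta(x/r)\mathcal A$, where
$\zeta\ge0$ is a cut-off function equal to $1$ on the unit ball. The
traces at the two ends of $I'$ and the source contribute $O(\mu)$. On
$\R^3$ the gradient of the cut-off contributes $O(R|I'|\mu/r)$, and we
let $r\to\infty$. On the torus we extend $\mathcal A$ periodically and
fix $r$ so that the ball of radius $r$ contains a period cell; the
contribution is then $O(R|I'|\mu)=O(\mu)$. In both cases
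$$
\int_{I'}\int_\Omega R^{-2}\rho^2\rmd x\,R\rmd t\lesssim\mu^{4/3},
$$
and we sum over $I'$.
\end{proof}

\end{document}
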